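\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\oq}{\otimes\Q}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\sign}{sign}
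\DeclareMathOperator{\im}{im}
\newcommand{\Top}{\mathrm{Top}}

\begin{document}

\title{Rational homotopy of Hamiltonian groups beyond group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a smooth projective complete intersection of complex dimension $n\ge 6$, other than a projective space or an odd dimensional quadric. We show that $\pi_k(\Ham(M))\oq\ne0$ for all large $k\equiv 2-n \pmod 4$. When $n\ge7$ the rank of each of these groups is at least the primitive Betti number of $M$. Thus Gromov's description of the symplectomorphism group of the quadric surface fails, even rationally, for all even dimensional quadrics of dimension at least six. The result also applies to Calabi--Yau hypersurfaces and hypersurfaces of general type, which have no Hamiltonian circle actions. The classes are commutators of Dehn twists with the Pontryagin--Weiss families of diffeomorphisms of a disc. They are detected by a signature calculation with generating functions.
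\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of results}

Our subject is the rational homotopy of the group $\Ham(M)$ of Hamiltonian diffeomorphisms of a closed symplectic manifold $(M,\om)$. In degrees $k\ge2$ it agrees with that of the full symplectomorphism group $\Symp(M)$.

In the first cases to be understood, all of this homotopy comes from compact Lie groups. For the quadric curve $Q^1=S^2$ the Hamiltonian group retracts onto $SO(3)$. Gromov~\cite{Gr} proved that for the quadric surface $Q^2=S^2\times S^2$ it retracts onto $SO(3)\times SO(3)$, and for $\cp^2$ onto $PU(3)$. When the two factors of $S^2\times S^2$ have different areas there are further rational classes, but Abreu and McDuff~\cite{AM} showed that these are built from compact subgroups by Samelson products.

In higher dimensions, Reznikov~\cite{Re} and K\c edra--McDuff~\cite{KM} used characteristic classes to show that much of the homotopy of a compact group survives in $\Ham(M)$. For instance, the rational homotopy of $SU(n)$ injects when $M$ is a flag manifold. This leaves the converse question. Does the Hamiltonian group of a manifold as symmetric as a quadric have any other rational homotopy? And what happens when no compact group acts? The usual way to find other classes is to vary $[\om]$ and count holomorphic curves in families, as in Seidel~\cite{Se} and L\^e--Ono~\cite{LO}. It is not available when $b_2(M)=1$.

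We treat these questions for complete intersections of complex dimension $n\ge6$. Unless $M$ is $\cp^n$ or an odd dimensional quadric, we find nonzero rational classes in every fourth degree from some point on. For $n\ge7$ there are, in each such degree, at least as many independent classes as there are independent vanishing cycles.

The classes have the form
\[
s\mapsto \tau\,\widetilde g_s\,\tau^{-1}\,\widetilde g_s^{\,-1},
\]
where $\tau$ is the Dehn twist in a Lagrangian sphere and $\widetilde g_s$ is the cotangent lift of a family of diffeomorphisms of that sphere. Such families were introduced by Dimitroglou Rizell and Evans~\cite{DE}. They showed that some are nontrivial in $T^*S^n$ and in the $A_m$ Milnor fibers, using an invariant with values in the finite group of homotopy spheres. We need an invariant with values in $\Q$ that works in closed manifolds.

For $g_s$ we take the families that arise from Weiss's discovery~\cite{We} that the Pontryagin classes of topological $\R^d$--bundles need not vanish in high degrees. Krannich and Kupers~\cite{KK} proved that for each $d\ge6$ these exist in infinitely many degrees. The total space of the corresponding disc bundle has nonzero signature defect. In Section~\ref{S:diff} we recall this and compute how the commutator acts on Lagrangian submanifolds. In Section~\ref{S:leg} we show that the defect vanishes for a bundle of embedded Legendrian planes. In Section~\ref{S:lag} we show that a null homotopy of the commutator would produce a bundle of Legendrian planes with nonzero defect. Section~\ref{S:ci} treats complete intersections.

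Homology has rational coefficients throughout, and a subscript $c$ on a group indicates compact supports.

\subsection{Complete intersections}

Let $M\subset\cp^{n+c}$ be a smooth complete intersection of complex dimension $n$ and multidegree $(d_1,\dots,d_c)$, with the Fubini--Study form. Its primitive homology is
\[
P_n(M):=\ker\bigl(H_n(M)\to H_n(\cp^{n+c})\bigr).
\]
This is zero only for linear spaces and odd dimensional quadrics. For a hypersurface of degree $d$ it has dimension $\bigl((d-1)^{n+2}+(-1)^n(d-1)\bigr)/d$.

\begin{theorem}\label{thm:main}
Let $M$ be as above, and let $k$ be an integer with
\begin{equation}\label{eq:k}
k>n+2c+2,\qquad k+n\equiv2\pmod 4 .
\end{equation}

{\rm(i)} If $n\ge7$, then $\dim\bigl(\pi_k(\Ham(M))\oq\bigr)\ge\dim P_n(M)$.

{\rm(ii)} If $n=6$ and $M$ is not linear, then $\pi_k(\Ham(M))\oq\ne0$.
\end{theorem}

\begin{cor}\label{cor:main}
Suppose that $n\ge6$ and $P_n(M)\neq0$. Then $\Ham(M)$ does not have the rational homotopy type of a Lie group or of a finite complex. In particular, for the quadric $Q^n$ with $n\ge6$ even, the map
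\[
\pi_*(SO(n+2))\oq\to\pi_*(\Ham(Q^n))\oq
\]
has infinite dimensional cokernel.
\end{cor}

The corollary follows because the rational homotopy of a connected topological group injects into its rational homology.

\begin{rmk}
(i) The first instance is that $\pi_{4i}(\Ham(Q^6))\oq\neq0$ for all $i\ge3$. For $Q^2$ the construction gives nothing, since $\Diff_c(\R^2)$ is contractible.

(ii) If $\sum d_i>n+c$, then $c_1(M)$ is a nonpositive multiple of $[\om]$, and $M$ has no nontrivial Hamiltonian circle action. Indeed, rotating an arc from the minimum to the maximum of a moment map would give a sphere with positive area and positive Chern number. So in this case no connected compact Lie group contributes to the homotopy of $\Ham(M)$.

(iii) The method gives no information about $\cp^n$, odd dimensional quadrics, or dimensions $n\le5$. We also do not determine the images of our classes in $\pi_*(\Diff(M))$ or in $H_*(B\Ham(M))$.
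\end{rmk}

\subsection{Lagrangian spheres}

Theorem~\ref{thm:main} is a special case of a result about manifolds that contain suitable Lagrangian spheres.

\begin{defn}
A Liouville domain $(W^{2m},\la)$ is \emph{$c$--framed} if it has an exact symplectic embedding in $\C^{m+c}$ with trivial symplectic normal bundle. A \emph{conical disc} in $W$ is an embedded $m$--disc $D$ with $D\cap\p W=\p D$ and $\la|_D=0$.

A Lagrangian sphere $L$ in a closed symplectic manifold $M$ is \emph{$c$--fillable} if there are a prequantization circle bundle $Y\to M$, a Legendrian lift $\La\subset Y$ of $L$, and a conical disc $D$ in a $c$--framed domain $W$, such that $(\p W,\p D)$ is isomorphic to $(Y,\La)$ as a cooriented contact pair.
\end{defn}

Any Liouville domain whose complex tangent bundle is stably trivial is $c$--framed for some $c$. To see this, embed $W$ in a Euclidean space by functions $x_i$, write $\la=\sum y_i\,dx_i$, and use the map $(x,y)$, adding zero coordinates if necessary.

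\begin{theorem}\label{thm:gen}
Let $M$ be a closed symplectic manifold of dimension $2n\ge12$ and let $k$ satisfy \eqref{eq:k}. To each Lagrangian sphere $L\subset M$, parametrized by $S^n$, one can assign a class $\psi_L\in\pi_k(\Ham(M))$, supported near $L$, with the following properties.

{\rm(i)} If $n\ge7$ and an integral combination $\sum a_i\psi_{L_i}$ has finite order, then $\sum a_i\,[L_i]\cdot[L']=0$ for every $c$--fillable sphere $L'$.

{\rm(ii)} If $n$ is even and $L$ is $c$--fillable, then $\psi_L$ has infinite order.
\end{theorem}

The same argument gives a rational counterpart of the main theorem of~\cite{DE}.

\begin{prop}\label{prop:cot}
If $n\ge6$, $k>n+2$ and $k+n\equiv2\pmod4$, then $\pi_k(\Symp_c(T^*S^n))\oq\ne0$.
\end{prop}

Here are the other sources of the method. The duality for difference functions in Section~\ref{ss:sign} is the generating function form of Sabloff duality; see Fuchs--Rutherford~\cite{FR}. Pairing cycles by means of an involution follows Browder--Livesay~\cite{BL}. Generating functions are used to constrain normal invariants of Lagrangians in~\cite{AACK}, and the torsion of families of Lagrangians in~\cite{CP}. In Section~\ref{ss:disc} we suspend and shrink a family as in~\cite{DE}, and then use embedding and doubling tricks familiar from microlocal sheaf theory~\cite{Gu,NS}.

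\section{Families of diffeomorphisms}\label{S:diff}

We first describe the Pontryagin--Weiss classes and their relation to the signature. We then define $\psi_L$ and compute its action on Lagrangian embeddings.

\subsection{Pontryagin--Weiss classes}

We use the following standard facts about topological manifolds~\cite{KS}. The rational Pontryagin classes $p_j$ are defined on $B\Top$. The signature of a closed oriented topological $4j$--manifold is the value of Hirzebruch's polynomial $\mathsf L_j=h_jp_j+(\text{products})$, where $h_j\ne0$.

A class in $\pi_k(\Diff_c(\R^d))$ is represented by a compactly supported diffeomorphism
\[
g\colon\R^k\times\R^d\to\R^k\times\R^d,\qquad g(s,x)=(s,g_s(x)).
\]
Assume that $k+d=4j-2$ and $d<2j$. The derivative $(s,x)\mapsto Dg_s(x)$ defines an element of the finite group $\pi_{4j-2}(GL_d(\R))$. Suppose that this element is zero, and choose a null homotopy $\eta$. The Alexander trick gives an isotopy from $g$ to the identity through compactly supported homeomorphisms, unique up to homotopy. This yields a second null homotopy of the stable derivative, now in $\Top$. Together the two null homotopies form an element of $\pi_{4j-1}(\Top)=\pi_{4j}(B\Top)$. Let $w(g)\in\Q$ be the value of $p_j$ on this element.

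The number $w(g)$ does not depend on $\eta$, because $p_j=0$ on $BO(d)$. It is additive in $g$. It changes sign when $g$ is conjugated by a reflection of $\R^d$, since this reverses the orientation of the sphere $S^{4j-1}$. Finally, it depends only on $g$ as a diffeomorphism of $\R^{4j-2}$ and on the stabilization of $\eta$. Hence it is unchanged if one of the parameters $s_i$ is regarded as a fiber coordinate. We call $g$ a \emph{Weiss family} if its derivative is null homotopic and $w(g)\ne0$.

\begin{theorem}[Krannich--Kupers~\cite{KK}]\label{thm:KK}
For all $d\ge6$ and $j\ge1$, the class $p_j$ is nonzero on $\pi_{4j}(B\Top(d))$.
\end{theorem}

Morlet's theorem~\cite[Essay V]{KS} says that comparing the derivative with the Alexander isotopy gives an isomorphism
\[
\pi_k(\Diff_c(\R^d))\cong\pi_{4j-1}(\Top(d)/O(d)).
\]
Under this isomorphism the image of $\alpha\in\pi_{4j-1}(\Top(d))$ corresponds to a family $g$ with null homotopic derivative and $w(g)=\pm p_j(\alpha)$; compare~\cite[Section 1.1]{KR}. So Weiss families exist whenever $6\le d<2j$.

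\begin{lemma}\label{le:beta}
Let $6\le n<2j$ and $k=4j-2-n$. There is a class $\beta\in\pi_k(\Diff_c(\R^n))$, represented by a Weiss family, on which conjugation by a reflection acts by $-1$. If $n\ge7$, it has a representative in which every $g_s$ preserves the coordinate $x_1$.
\end{lemma}

\begin{proof}
Take a Weiss family and subtract its conjugate by a reflection. This doubles $w$. If $n\ge7$, do this in $\pi_{k+1}(\Diff_c(\R^{n-1}))$ and then regard one parameter as the coordinate $x_1$.
\end{proof}

We fix such a class $\beta$. Its nonzero multiples are also represented by Weiss families. If $L$ is a connected oriented $n$--manifold, we write $\beta_L\in\pi_k(\Diff_c(L))$ for the image of $\beta$ under an orientation preserving chart. Any two such charts are isotopic, so $\beta_L$ is well defined. An orientation reversing chart gives $-\beta_L$.

\subsection{The signature defect}

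Let $P$ be a closed topological $(4j-1)$--manifold with a stable framing $\phi$, and suppose that $P$ bounds a compact oriented manifold $V$. The framing defines relative Pontryagin classes of $V$. The \emph{signature defect}
\[
\delta(P,\phi):=\langle\mathsf L_j(V,\phi),[V,\p V]\rangle-\sign(V)
\]
does not depend on $V$, by the signature theorem and Novikov additivity. We need two properties, both immediate from the definition.

\smallskip
{\bf(D1)} If $V$ is a framed cobordism from $(P_0,\phi_0)$ to $(P_1,\phi_1)$, then $\delta(P_1,\phi_1)-\delta(P_0,\phi_0)=-\sign(V)$.

{\bf(D2)} Changing $\phi$ by an orientation preserving map $P\to\Top$ changes $\delta$ by $\pm h_j$ times the $p_j$--number of the associated bundle over the suspension of $P$. (Cup products vanish in a suspension.)
\smallskip

\begin{defn}
Let $A$ be a manifold with $\ell+\dim A=4j-1$. Consider a smooth bundle over $\R^\ell$ with fiber $A$, whose total space is identified with $\R^\ell\times A$ outside a compact set. We say that it has \emph{Weiss type} if, compatibly with this identification, it is obtained as follows. Take a product coordinate box in $\R^\ell\times A$ and regroup its coordinates as $\R\times\R^k\times\R^d$, the last $d$ being coordinates on $A$. Cut along $\{0\}\times\R^k\times\R^d$ and reglue by a Weiss family supported in the box.
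\end{defn}

A bundle of Weiss type remains so if some base coordinates are regarded as fiber coordinates, or if the fiber is changed outside a sufficiently large compact set.

Let $X=S^\ell\times\T^N$, where $\T^N$ is the torus. Give $S^\ell$ the stable framing that extends over the disc. Then a trivialization of the vertical tangent bundle $T^v\Si$ of any bundle $\Si\to S^\ell$ determines a stable framing of $\Si$. For $X$ itself we use the invariant framing of $\T^N$. The resulting framing extends over $D^{\ell+1}\times\T^N$, so $\delta(X)=0$.

\begin{lemma}\label{le:defect}
Take a bundle of Weiss type over $\R^\ell$ with fiber $\R^N$, and insert $b\ge1$ disjoint translates of its nontrivial part into a chart $\R^\ell\times\R^N$ of $X$. Let $\Si\to S^\ell$ be the resulting bundle. Then $T^v\Si$ has a trivialization $\phi$ with $\delta(\Si,\phi)\ne0$.
\end{lemma}

\begin{proof}
After a homotopy, the vertical framing of $X$ is constant in each of the $b$ coordinate boxes. The vertical derivative of the regluing map is block triangular, and its diagonal blocks are the identity and $Dg_s$. Therefore the null homotopy $\eta$, spread over a collar of each cut, gives a trivialization $\phi$ of $T^v\Si$.

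The Alexander isotopy, spread over the same collars, gives a homeomorphism $\Si\to X$. Under it the two stable framings agree outside the collars. On each collar they differ by the element of $\pi_{4j-1}(\Top)$ that defines $w(g)$. By (D2), $\delta(\Si,\phi)=\pm b\,h_j\,w(g)\neq0$.
\end{proof}

\subsection{Commutators with Dehn twists}

The model Dehn twist $\tau\in\Symp_c(T^*S^n)$ moves a covector $\zeta\ne0$ by the unit speed geodesic flow for time $\theta(|\zeta|)$, and it is the antipodal map on the zero section. We take $\theta$ to be affine near $0$ with $\theta(0)=\pi$, to have negative derivative on an interval $[0,\eps)$, and to vanish on $[\eps,\infty)$.

Place a representative $g_s$ of $\beta$ in a normal coordinate chart centered at a point $o\in S^n$, and let $\widetilde g_s$ be its cotangent lift. Set
\begin{equation}\label{eq:psi}
\psi_s:=\tau\,\widetilde g_s\,\tau^{-1}\,\widetilde g_s^{\,-1}.
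\end{equation}
This family is supported in $\{|\zeta|\le C\eps\}$, where $C$ depends only on bounds for the derivatives of $g_s^{\pm1}$. Its homotopy class does not change if we decrease $\eps$, or if we rescale $g_s$ so that its support shrinks toward $o$. The constant $C$ stays bounded under this rescaling.

If $L\subset M$ is a parametrized Lagrangian sphere, we implant $\psi_s$ in a Weinstein neighborhood of $L$. Since $H^1_c(T^*S^n)=0$, the maps obtained are Hamiltonian. They define the class $\psi_L\in\pi_k(\Ham(M))$.

Given a Lagrangian embedding $\iota\colon L'\to M$, let $\Ee_\iota$ be the space of Lagrangian embeddings of $L'$, based at $\iota$. Composition with $\iota$ defines homomorphisms from $\pi_k(\Ham(M))$ and from $\pi_k(\Diff(L'))$ to $\pi_k(\Ee_\iota)$. Part (iii) of the next lemma is due to Dimitroglou Rizell and Evans~\cite{DE}.

\begin{lemma}\label{le:restrict}
{\rm(i)} Let $n\ge7$, and let $L'$ be closed, connected and oriented. Then in $\pi_k(\Ee_\iota)$
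\[
\psi_L\circ\iota=\pm\bigl([L]\cdot[L']\bigr)\;\iota\circ\beta_{L'},
\]
with a sign that depends only on $n$.

{\rm(ii)} If $n$ is even and $\iota$ is the inclusion of $L$, then $\psi_L\circ\iota=-2\,\iota\circ\beta_L$.

{\rm(iii)} If $\iota$ is the inclusion of a cotangent fiber $L'$ in $T^*S^n$, then $\psi\circ\iota=\pm\,\iota\circ\beta_{L'}$ among Lagrangian embeddings that agree with $\iota$ outside a compact set.
\end{lemma}

\begin{proof}
(i) The formula is unaffected by a Lagrangian isotopy of $\iota$, since both sides are transported along the same path of base points. So we may assume that $L'$ meets $L$ transversally in points $y_1,\dots,y_m\ne o$ on the geodesic through $o$ in the $x_1$--direction. We may also assume that near $L$ it is the union of the cotangent fibers over these points. Choose $\eps$ so small that $\psi_s$ is supported in this neighborhood of $L$.

Over $S^n\setminus\{y_i\}$, the Lagrangian $\tau^{-1}(T^*_{y_i}S^n)$ is the graph of $df_i$, where $f_i$ is a function of the distance to $y_i$. Hence $df_i(o)=c_i\,dx_1$. The constants $c_i$ are distinct because the graphs are disjoint. Make a $C^1$--small change of $f_i$ near $o$, so that $df_i=c_i\,dx_1$ on a small ball $B$ around $o$. Applying $\tau$ gives a small isotopy of $L'$, supported near one point of each fiber $T^*_{y_i}S^n$. The new $L'$ is embedded and is disjoint from $T^*B$. Rescale $g_s$ so that it is supported in $B$.

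Now $\widetilde g_s^{\,-1}$ is the identity on $L'$. Since $g_s$ preserves $x_1$, the map $\widetilde g_s$ preserves the graph of each $c_i\,dx_1$ and acts on it by $g_s$. Therefore $\psi_s$ preserves $L'$. It acts by $g_s$ in each of the disjoint charts
\[
B\to L',\qquad x\mapsto\tau(x,c_i\,dx_1),
\]
and by the identity elsewhere. By the rotational symmetry of $\tau$, the orientation sign of the $i$th chart is the local intersection number of $L$ and $L'$ at $y_i$, up to a universal sign. The formula follows.

(ii) On the zero section $\psi_s=a\,g_s\,a^{-1}g_s^{-1}$, where $a$ is the antipodal map. For even $n$ this map reverses orientation.

(iii) Argue as in (i) with $m=1$ and $y_1=-o$. Then $c_1=0$, so $g_s$ need not preserve $x_1$.
\end{proof}

\section{Families of Legendrian planes}\label{S:leg}

Let $A$ be a properly embedded submanifold of a manifold $Y$. By an \emph{$\ell$--family based at $A$} we mean a closed submanifold of $\R^\ell\times Y$ that submerses onto $\R^\ell$ and equals $\R^\ell\times A$ outside a compact set. Here ``closed'' means closed as a subset. Such a family is a bundle with fiber $A$, and its fibers are embedded in $Y$. This section proves the following result.

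\begin{prop}\label{prop:leg}
If $\ell>N+1$, then no $\ell$--family of Legendrian submanifolds of $J^1\R^N$ based at the zero section has Weiss type.
\end{prop}

We write $\ell+N=4j-1$ and $X=S^\ell\times\T^N$. The hypothesis gives $N<2j<\ell$. In particular
\begin{equation}\label{eq:mid}
H_{2j}(X)=0 .
\end{equation}

\subsection{Generating functions}

For even $r$, let $\mathsf Q$ be the standard quadratic form of signature zero on $\R^r$. A \emph{generating function} on a compact manifold $B$ is a function $F(x,\xi)$ on $B\times\R^r$ that equals $\mathsf Q$ outside a compact set and for which $\p_\xi F$ is transverse to zero. Set $\Si_F:=\{\p_\xi F=0\}$. We say that $F$ \emph{generates} a Legendrian submanifold $K\subset J^1B$ if $(x,\xi)\mapsto(x,\p_xF,F)$ maps $\Si_F$ diffeomorphically onto $K$. We use two results.

\smallskip
{\bf(G1)} (Chekanov~\cite{Ch}.) If $B$ is closed, every Legendrian submanifold of $J^1B$ that is Legendrian isotopic to the zero section has a generating function.

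{\bf(G2)} (Kragh~\cite{Kr}, using B\"okstedt~\cite{Bo}.) Let $\Mm_r$ be the space of functions on $\R^r$ that equal $\mathsf Q$ outside a compact set and have a single critical point, which is nondegenerate and has value $0$. Then the stable space $\Mm_\infty=\operatorname{colim}\Mm_r$ is simply connected and has finite homotopy groups.
\smallskip

The stabilization in (G2) adds a quadratic form in new variables and cuts off far away. It does not change the Legendrian that is generated.

\begin{lemma}\label{le:gf}
Let $\Kk$ be an $\ell$--family of Legendrians in $J^1\R^N$ based at the zero section. For $b\ge1$, insert $b$ disjoint translates of $\Kk$ into the constant family of zero sections of $J^1\T^N$, obtaining Legendrians $K_s$, $s\in S^\ell$. For some $b$ there is a generating function $F$ on $X$ such that $F_s$ generates $K_s$ for every $s$.
\end{lemma}

\begin{proof}
The contact form of $J^1\R^N$ vanishes on the fibers of $\Kk$, so on $\Kk$ it equals $\sum p_i\,ds_i$ for some functions $p_i$. These functions embed $\Kk$ as a Legendrian $\widehat\Kk\subset J^1\R^{\ell+N}$. It agrees with the zero section except over the interior of a box $I\subset\R^{\ell+N}$.

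The family $\Kk$ followed by its mirror image in the $s_1$--direction is null homotopic. So the associated Legendrian in $J^1S^{\ell+N}$ is isotopic to the zero section. By (G1) it has a generating function. Restricting this function to $I$ gives a generating function for $\widehat\Kk$ over $I$.

Its restriction to $\p I$ is a map $S^{\ell+N-1}\to\Mm_r$. By (G2) this map has finite order $b$ in $\pi_{\ell+N-1}(\Mm_\infty)$. Place $b$ translates of $I$ side by side in the $s_1$--direction in $X$. After stabilization, the $b$ boundary maps extend to a smooth map from the complement of the boxes to some $\Mm_r$. This gives $F$. The transversality condition holds for each $F_s$ because $\Si_F\to S^\ell$ is a submersion.
\end{proof}

\subsection{The framing of the critical manifold}

Since $\Si_F$ is a regular zero set in $X\times\R^r$, it inherits a stable framing $\phi_F$. The next lemma shows that the defect of $\phi_F$ depends only on the smooth bundle $\Si_F\to S^\ell$.

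\begin{lemma}\label{le:framing}
Let $F$ be as in Lemma~\ref{le:gf}. For every trivialization $\phi$ of $T^v\Si_F$ we have $\delta(\Si_F,\phi)=\pm\delta(\Si_F,\phi_F)$.
\end{lemma}

\begin{proof}
At a point of $\Si_F$ write the Hessian of $F_s$ in the variables $(x,\xi)$ as
\[
H=\begin{pmatrix}A&B^T\\B&C\end{pmatrix}.
\]
The map $(B\ C)\colon\R^{N+r}\to\R^r$ is onto with kernel $T^v\Si_F$. The resulting isomorphism $T^v\Si_F\oplus\R^r\cong\R^{N+r}$ defines $\phi_F$.

Let $\Pi$ be the orthogonal projection of $\R^{N+r}$ onto $\R^N$, and put $G=\Pi+iH$. If $Gv=0$, then the real part of $\bar v^TGv$ gives $\Pi v=0$, and so $Hv=0$. Since $(B\ C)$ is onto, this forces $v=0$. Thus $G$ is invertible. For $0<t\le1$ the matrix $(1-t)G+t\cdot 1$ is also invertible, since its Hermitian part is positive definite. So $G\colon\Si_F\to GL_{N+r}(\C)$ is null homotopic.

Further, $G$ maps $T^v\Si_F\otimes\C$ isomorphically onto $\C^N$, and it induces multiplication by $i$ on the quotient $\C^r$. Therefore $\phi_F\otimes\C$ is homotopic to the stabilization of a trivialization of the rank $N$ bundle $T^v\Si_F\otimes\C$.

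It follows that $\phi$ and $\phi_F$ differ by a map whose complexification factors, up to homotopy, through $GL_N(\C)$. As $N<2j$, the associated bundle over the suspension has $p_j=\pm c_{2j}=0$. Now apply (D2). The sign accounts for a possible change of orientation.
\end{proof}

\subsection{The signature calculation}\label{ss:sign}

We now use the fact that the $K_s$ are embedded.

\begin{lemma}\label{le:sign}
Let $F$ be a generating function on $X$ such that each $F_s$ generates an embedded Legendrian in $J^1\T^N$, and one of them generates the zero section. Then $\delta(\Si_F,\phi_F)=0$.
\end{lemma}

\begin{proof}
{\bf Step 1: a framed cobordism.}
Let $Z=[0,1]\times X$. Choose a generic generating function $\widetilde F$ on $Z$ that equals $\mathsf Q$ near $\{0\}\times X$ and $F$ near $\{1\}\times X$. Then $V:=\Si_{\widetilde F}$ is a framed cobordism of dimension $4j$ from $X$ to $(\Si_F,\phi_F)$. By (D1) it suffices to prove that $\sign(V)=0$.

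\smallskip
{\bf Step 2: the difference function.}
On $E:=Z\times\R^r\times\R^r$ set
\[
\Delta(z,\xi,\xi')=\widetilde F(z,\xi)-\widetilde F(z,\xi'),\qquad\sigma(z,\xi,\xi')=(z,\xi',\xi).
\]
Then $\Delta\circ\sigma=-\Delta$. The function $\Delta-\mathsf Q(\xi)+\mathsf Q(\xi')$ is bounded and has bounded derivative. We cut it off radially at a large radius. This creates no new critical points in any fiber and preserves the identity $\Delta\circ\sigma=-\Delta$. So we may assume that outside a compact set $\Delta$ is a quadratic form of index $r$.

Off the diagonal $\xi=\xi'$, the equations $\Delta=0$, $d\Delta=0$ are overdetermined by one. They have no solutions near $\p E$, because $F$ and $\mathsf Q$ generate embedded Legendrians. By multijet transversality they have no solutions at all when $\widetilde F$ is generic. Hence the critical set of $\Delta$ at level $0$ is the diagonal copy of $V$.

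The functions $u=\xi-\xi'$ and $y=\p_\xi\widetilde F(z,(\xi+\xi')/2)$ are normal coordinates along $V$. In terms of them,
\begin{equation}\label{eq:normal}
\Delta=u\cdot y+O(|u|^3),\qquad\sigma(u,y)=(-u,y).
\end{equation}
So $V$ is a nondegenerate critical manifold of index $r$ with trivial negative bundle, and $0$ is an isolated critical value.

The same reasoning applies to the restriction $\Delta_s$ of $\Delta$ to $\{1\}\times\{s\}\times\T^N\times\R^{2r}$. Since $F_s$ generates an embedded Legendrian, the only critical points of $\Delta_s$ at level $0$ lie on the diagonal, and they form a nondegenerate critical manifold. By compactness of $S^\ell$ we can choose $0<\eps<C$ so that every nonzero critical value of $\Delta$, and of every $\Delta_s$, has absolute value in $(\eps,C)$.

\smallskip
{\bf Step 3: the pairing.}
Put $\mu=2j+r=\frac12\dim E$ and $E^a=\{\Delta\le a\}$. For $a<b$ in $\{\pm\eps,\pm C\}$ write
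\[
H(a,b)=H_\mu(E^b,E^a),\qquad H^\p(a,b)=H_\mu(E^b\cap\p E,\,E^a\cap\p E).
\]
The involution $\sigma$ takes $(E^{-a},E^{-b})$ to $(\{\Delta\ge a\},\{\Delta\ge b\})$. Therefore intersection numbers define a pairing
\[
H(a,b)\times H(-b,-a)\to\Q,\qquad\langle\alpha,\alpha'\rangle=\alpha\cdot\sigma_*\alpha' ,
\]
which is compatible with the maps induced by inclusions.

By Lefschetz duality for $\Delta^{-1}[a,b]$, the pairing becomes perfect when the second group is taken relative to $\p E$. Noncompactness causes no difficulty. At infinity $\Delta=|\zeta_+|^2-|\zeta_-|^2$ in suitable linear coordinates. The part of $\Delta^{-1}[a,b]$ where $|\zeta_+||\zeta_-|$ is large is a product cobordism made of gradient lines, and may be discarded. From the exact sequence for $\p E$ we conclude:
\begin{equation}\label{eq:dual}
\text{if }H^\p(-b,-a)=0\text{ and }\langle\,\cdot\,,\alpha'\rangle=0,\text{ then }\alpha'=0 .
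\end{equation}

\smallskip
{\bf Step 4: three homology groups.}

(a) $H(-\eps,\eps)\cong H_{2j}(V)$, and the pairing on this group is, up to an overall sign, the intersection form of $V$. Indeed, by \eqref{eq:normal} the Thom isomorphism sends a cycle in $V$ to its product with a disc in $\{y=-u\}$. The involution takes this disc to a disc in $\{y=u\}$, which meets it transversally in one point. The sign is the same on all components of $V$, because $V$ is oriented by its normal coordinates.

(b) $H(-C,C)=0$. Since $\Delta$ is quadratic of index $r$ at infinity and all its critical values lie in $(-C,C)$, this group is $H_{2j}(Z)$. It vanishes by \eqref{eq:mid}.

(c) $H^\p(-\eps,C)=0$. Over $\{0\}\times X$ the function $\Delta$ is a quadratic form, and the group is $H_{2j}(X)=0$. Over $\{1\}\times X$, the numbers $-C$ and $-\eps$ are regular values of every $\Delta_s$. Hence the pairs
\[
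\bigl(\{\Delta_s\le-\eps\},\{\Delta_s\le-C\}\bigr),\qquad s\in S^\ell,
\]
form a locally trivial bundle. When $F_s$ generates the zero section, $\Delta_s$ has no nonzero critical value, and the pair is acyclic. So the total pair is acyclic, and we may replace $-\eps$ by $-C$. The group is then $H_{2j}(X)=0$, as in (b).

\smallskip
{\bf Step 5: conclusion.}
Consider the maps induced by inclusion
\[
H(-C,\eps)\xrightarrow{\ f\ }H(-\eps,\eps)\xrightarrow{\ f'\ }H(-\eps,C).
\]
They are adjoint: $\langle f\alpha,v\rangle=\langle\alpha,f'v\rangle$. By (c) and \eqref{eq:dual}, the orthogonal complement of $\im f$ is $\ker f'$.

The composite $f'f$ factors through $H(-C,C)$, so $\im f\subset\ker f'$ by (b). Conversely, $\ker f'$ is the image of the boundary map from $H_{\mu+1}(E^C,E^\eps)$, and this map factors through $f$. Thus $\im f=\ker f'$ is its own orthogonal complement. A symmetric form with such a subspace has signature zero. By (a), $\sign(V)=0$.
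\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:leg}]
Suppose that $\Kk$ has Weiss type, and choose $b$ and $F$ by Lemma~\ref{le:gf}. The bundle $\Si_F\to S^\ell$ is the one considered in Lemma~\ref{le:defect}, so it has a vertical framing with nonzero defect. This contradicts Lemmas~\ref{le:framing} and~\ref{le:sign}.
\end{proof}

\section{Families of Lagrangians}\label{S:lag}

We now transfer Proposition~\ref{prop:leg}, first to Lagrangian discs in Liouville domains and then to Lagrangian spheres in closed manifolds.

\subsection{Conical discs}\label{ss:disc}

Let $D$ be a conical disc in a Liouville domain $(W,\la)$. Since $\la|_D=0$, the Liouville vector field is tangent to $D$. So $D$ extends to a Lagrangian plane $\widehat D$ in the completion $\widehat W$ that is invariant under the Liouville flow $\varphi^t$.

\begin{prop}\label{prop:disc}
Let $W$ be $c$--framed of dimension $2m\ge4$. If $\ell>m+2c+1$, then no $\ell$--family of Lagrangians in $\widehat W$ based at $\widehat D$ has Weiss type.
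\end{prop}

\begin{proof}
Suppose that $\Ll\subset\R^\ell\times\widehat W$ is such a family, and put $N=m+c$. We shall convert $\Ll$ into an $(\ell-c)$--family of Weiss type in $J^1\R^N$. Since $\ell-c>N+1$, this will contradict Proposition~\ref{prop:leg}.

\smallskip
{\bf Step 1: suspension.}
On each fiber of $\Ll$ the form $\la$ is closed and compactly supported. The fiber is diffeomorphic to $\R^m$, so $\la$ has a unique compactly supported primitive there. These primitives form a function $z$ on $\Ll$, and $dz-\la=\sum p_i\,ds_i$ for some compactly supported functions $p_i$.

Write $s=(s',q)$ with $q\in\R^c$, and let $p$ denote the last $c$ of the $p_i$. For fixed $s'$, the map $(s',q,x)\mapsto(x,q,p,z)$ embeds the corresponding part of $\Ll$ as a Legendrian in
\[
\mathcal C=\widehat W\times T^*\R^c\times\R,\qquad\text{with contact form } dz-\la-p\,dq .
\]
We obtain an $(\ell-c)$--family of Legendrians based at $A\times\{0\}$, where $A:=\widehat D\times\R^c$. Its total space is still $\Ll$, so it has Weiss type.

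\smallskip
{\bf Step 2: shrinking.}
The maps
\[
(x,q,p,z)\mapsto(\varphi^{-t}x,\,e^{-t/2}q,\,e^{-t/2}p,\,e^{-t}z)
\]
are contactomorphisms of $\mathcal C$ that preserve $A\times\{0\}$. For large $t$ they carry any compact set into any given neighborhood of $W\times\{0\}\times\{0\}$. So we may assume that our family is constant outside as small a neighborhood of this set as we wish.

\smallskip
{\bf Step 3: embedding in a sphere.}
The exact embedding $W\to\C^N$ lifts to a contact embedding $W\times\R\to\C^N\times\R\subset S^{2N+1}$ with trivial conformal symplectic normal bundle. Rescaling by the Liouville flow, we get such an embedding for a slightly larger domain as well. We apply the neighborhood theorem for contact submanifolds~\cite[Section 2.5]{Ge}. It shows that some neighborhood $U\times(-\eps,\eps)$ of $W\times\{0\}\times\{0\}$ in $\mathcal C$ embeds as an open subset of the standard contact sphere $S^{2N+1}$.

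\smallskip
{\bf Step 4: doubling.}
Choose a closed $N$--disc $B\subset A\cap U$ that contains $D\times\{0\}$ in its interior. Identify a neighborhood of $B\times\{0\}$ with a neighborhood of $B$ in $J^1A$, preserving the contact forms. Let $v\colon B\to[0,1]$ be smooth and positive in the interior, equal to $1$ near $D\times\{0\}$, and equal to $\operatorname{dist}(\cdot,\p B)^{3/2}$ near $\p B$. For small $h>0$ the two graphs $z=\pm hv$ form the front of a Legendrian sphere $K$. Shrinking $B$ and $h$ shows that $K$ is the standard Legendrian unknot.

Choose a neighborhood $U'\subset U$ of $W\times\{0\}$ whose closure meets $A$ only in the interior of $\{v=1\}$. If $h$ is small enough, then
\[
K\cap(U'\times\R)=(A\cap U')\times\{-h,h\}.
\]
By Step 2 we may assume that our family is constant outside a compact subset of $U'\times(-h,h)$. Translate it by $-h$ in the $z$--direction and substitute it for the lower sheet of $K$. It does not meet the upper sheet. The result is an $(\ell-c)$--family of embedded Legendrians in $S^{2N+1}$ that is based at $K$ and has Weiss type.

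\smallskip
{\bf Step 5: removing a point.}
There is a contactomorphism of $S^{2N+1}$ taking $K$ to the real sphere $S^{2N+1}\cap\R^{N+1}$. Now remove a point of the upper sheet, near which the family is constant. Contact stereographic projection identifies the complement of this point with $J^1\R^N$, and the rest of the real sphere with the zero section. This gives the required family.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cot}]
The disc bundle in $T^*S^n\subset T^*\R^{n+1}$ is $1$--framed, and its fibers are conical discs. Let $\iota$ be the inclusion of a cotangent fiber. Suppose that the family \eqref{eq:psi} has finite order in $\pi_k(\Symp_c(T^*S^n))$. By Lemma~\ref{le:restrict}(iii) there are a Weiss family $g$ and a compactly supported homotopy of Lagrangian embeddings $\iota_{s,t}$ from $\iota$ to $\iota\circ g_s$. We take it to be constant near $t=0$ and $t=1$.

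The images of the $\iota_{s,t}$ form a $(k+1)$--family based at the fiber. As a bundle it is obtained from the product by cutting along $t=1$ and regluing by $g$. Since $k+1>n+3$, this contradicts Proposition~\ref{prop:disc}.
\end{proof}

\subsection{Fillable spheres}

A Hamiltonian isotopy of a closed manifold cannot be shrunk. However, it lifts to the prequantization bundle, and from there it extends over a filling.

\begin{prop}\label{prop:sphere}
Let $\iota\colon L\to M^{2n}$ be the inclusion of a $c$--fillable Lagrangian sphere, where $n\ge6$, and let $k$ satisfy \eqref{eq:k}. Then $\iota\circ\beta_L$ has infinite order in $\pi_k(\Ee_\iota)$.
\end{prop}

\begin{proof}
Otherwise there is a Weiss family $g$, placed in a chart of $L$, such that $s\mapsto\iota\circ g_s$ is null homotopic in $\Ee_\iota$. Because $H^1(L)=0$, an isotopy of Lagrangian embeddings extends to a Hamiltonian isotopy, and this can be done with parameters. So there are Hamiltonians $H_{s,t}$, $t\in[0,1]$, whose time one maps restrict to $g_s$ on $L$. They vanish for $s$ outside a compact subset of $\R^k$.

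Let $Y,\La,W,D$ be as in the definition of fillability, and let $\alpha$ be the connection form on $Y$. The pullback of $H_{s,t}$ generates an isotopy of $Y$ that preserves $\alpha$ and covers the Hamiltonian isotopy. Its time one map $\Phi_s$ takes $\La$ to another Legendrian lift of $L$. This lift is the rotation of $\La$ through some angle $\vartheta(s)\in S^1$. Since $k\ge2$, the map $\vartheta$ has a compactly supported lift to $\R$. Adding a suitable multiple of this lift to $H_{s,t}$, we arrange that
\[
\Phi_s(\La)=\La,\qquad\Phi_s|_\La=g_s ,
\]
where $\La$ is identified with $L$ by the projection.

Identify the end of $\widehat W$ with $\bigl([\rho_0,\infty)\times Y,\ \rho\alpha\bigr)$. There $\widehat D$ is $[\rho_0,\infty)\times\La$. Choose a function $\chi(\rho)$ that vanishes near $\rho_0$ and equals $\rho$ for $\rho\ge\rho_1$. The Hamiltonians $\chi(\rho)H_{s,t}$ extend by zero to $\widehat W$. They are invariant under the circle action on $Y$, so their flows preserve $\rho$ and are complete. The time one map $\Psi_s$ is given by $(\rho,y)\mapsto(\rho,\Phi_s(y))$ for $\rho\ge\rho_1$.

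The Lagrangians $\Psi_s(\widehat D)$ therefore form a $k$--family based at $\widehat D$. Fix $\rho_2>\rho_1$. The part of this family inside the hypersurface $\{\rho=\rho_2\}$ is trivialized by the maps $\Psi_s$. The part outside is constant. The two trivializations differ along $\R^k\times\{\rho_2\}\times\La$ by $g$. So the family has Weiss type.

Since $\dim D=n+1$ and $k>(n+1)+2c+1$, this contradicts Proposition~\ref{prop:disc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Write $k+n=4j-2$. Then \eqref{eq:k} implies $n<2j$, so $\beta$ and $\psi_L$ are defined.

For (i), let $\iota$ be the inclusion of $L'$. By Lemma~\ref{le:restrict}(i), composition with $\iota$ sends $\sum a_i\psi_{L_i}$ to
\[
\pm\Bigl(\sum a_i\,[L_i]\cdot[L']\Bigr)\,\iota\circ\beta_{L'} .
\]
By Proposition~\ref{prop:sphere} this has finite order only if the coefficient vanishes. Part (ii) follows in the same way from Lemma~\ref{le:restrict}(ii).
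\end{proof}

\section{Vanishing cycles in complete intersections}\label{S:ci}

It remains to find enough fillable spheres. The filling will be the Milnor fiber of the affine cone over $M$. Both the sphere and the disc will be components of real loci.

\begin{lemma}\label{le:ci}
Let $M\subset\cp^{n+c}$ be a smooth complete intersection of dimension $n\ge2$ that is not linear. Then $M$ contains a $c$--fillable Lagrangian sphere, and $P_n(M)$ is spanned by the classes of such spheres.
\end{lemma}

\begin{proof}
By Moser's theorem, the symplectomorphism type of $M$ depends only on $n$ and the multidegree. So we are free to choose the equations. Assume that $d_1\ge2$.

Choose real forms $f_2,\dots,f_c$ defining a smooth $(n+1)$--fold $M'$ through the point $o=[1:0:\dots:0]$. By Bertini's theorem there is a real form $f_0$ of degree $d_1$ such that $M'\cap\{f_0=0\}$ is singular only at $o$, and such that $f_0/z_0^{d_1}$ has a nondegenerate local maximum at $o$ on $M'(\R)$. Put $f_1=f_0+\kappa z_0^{d_1}$ with $\kappa>0$ small, and let $M=M'\cap\{f_1=0\}$.

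Then $M$ is smooth, and $M(\R)$ has a small spherical component $L$ near $o$. This sphere is Lagrangian, and it is the vanishing cycle of the node. It bounds a ball in $M'(\R)$. Lift this ball to a ball $B$ in the unit sphere of $\R^{n+c+1}$ with $z_0>0$. Then $f_1$ is positive in the interior of $B$ and vanishes transversally on $\La:=\p B$.

Let $f=(f_1,\dots,f_c)$. For small $v\in\R^c$, let $W_v$ and $Y_v$ be the intersections of $f^{-1}(v)$ with the unit ball and the unit sphere of $\C^{n+c+1}$. Give them the restriction of the standard radial Liouville form $\la$, which vanishes on $\R^{n+c+1}$. The link $Y_0$ is a prequantization bundle of $M$, and $\La$ is a Legendrian lift of $L$. The $Y_v$ form a smooth family of contact manifolds. Their real points near $\La$ form a smooth family of Legendrian spheres $\La_v$. By Gray's theorem and Legendrian isotopy extension, $(Y_v,\La_v)\cong(Y_0,\La)$.

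For $v=(\eps,0,\dots,0)$ with $\eps>0$ small, the real locus of $W_v$ has the component
\[
D=\{tx:\ x\in B,\ 0<t\le1,\ t^{d_1}f_1(x)=\eps\}\ \cong\ \{x\in B: f_1(x)\ge\eps\}.
\]
This is an $(n+1)$--disc with boundary $\La_v$. The map $f$ is a submersion along $D$, because the cone over $M'$ is smooth there and the radial derivative of $f_1$ is nonzero. So $D$ persists when $v$ is moved slightly in $\R^c$.

The critical values of $f$ lie in a proper algebraic subset of $\C^c$. We may therefore move $v$ to a real regular value. Then $W_v$ is a Liouville domain whose normal bundle is trivialized by $df$, and $D$ is a conical disc in it. Thus $L$ is $c$--fillable.

By Lefschetz theory~\cite{La}, the vanishing cycles of the degree $d_1$ hypersurface sections of $M'$ are conjugate up to sign under the monodromy. They span $\ker(H_n(M)\to H_n(M'))$, which equals $P_n(M)$. The monodromy is realized by symplectomorphisms of $M$, again by Moser's theorem. Since $M$ is simply connected, these lift to contactomorphisms of $Y_0$. So they take $c$--fillable spheres to $c$--fillable spheres.
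\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (ii) follows from Lemma~\ref{le:ci} and Theorem~\ref{thm:gen}(ii).

For (i) we may assume that $P_n(M)\neq0$. Choose $c$--fillable spheres $L_1,\dots,L_b$ whose classes form a basis of $P_n(M)$. Suppose that $\sum a_i\psi_{L_i}$ has finite order. By Theorem~\ref{thm:gen}(i), the class $\sum a_i[L_i]$ is orthogonal to all of $P_n(M)$. The intersection form on $P_n(M)$ is nondegenerate, so every $a_i$ is zero. Hence $\psi_{L_1},\dots,\psi_{L_b}$ are linearly independent in $\pi_k(\Ham(M))\oq$.
\end{proof}

\end{document}
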